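\documentclass[11pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Order of decay in partial regularity]{The order of decay in partial regularity and $W^{2,\e}$ estimates for solutions of fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider viscosity solutions of smooth equations $F(D^2u)=0$ in $\R^n$ with ellipticity ratio $K$. We show that the smallest possible codimension of the singular set and the best exponent of integrability of the Hessian both lie between $K^{-2n}$ and $K^{-cn}$. Here $c>0$ is an absolute constant, and $n$ and $K$ exceed absolute constants. Thus the partial regularity theorem of Armstrong--Silvestre--Smart, with the polynomial rates of Le and Mooney, is optimal up to a constant factor in the exponent. Even for one fixed ellipticity ratio, the codimension can be exponentially small in the dimension.
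\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

In this paper, we determine, up to an absolute constant in the exponent, how the size of the singular set and the integrability of the Hessian for solutions of $F(D^2u)=0$ depend on the dimension and on the ellipticity ratio.

We begin with some background. Nadirashvili and Vl\u{a}du\c{t} \cite{NV1,NV2} discovered that such solutions need not be $C^2$ when $F$ is neither convex nor concave; see \cite{NTV,Four} for examples in dimensions five and four. Armstrong, Silvestre and Smart \cite{ASS} combined Lin's $W^{2,\e}$ estimate \cite{Lin,CC} with Savin's theorem on flat solutions \cite{Sa}. They proved that the singular set has Hausdorff dimension at most $n-\e$ when $DF$ is uniformly continuous. Chu \cite{Chu} showed that, for merely Lipschitz $F$, the set of points with no $C^2$ neighborhood can have positive measure. Under the hypotheses of \cite{ASS}, however, the examples that we know of in the literature have singular sets of codimension at least four.

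Let $\mathcal S_n$ be the space of real symmetric $n\times n$ matrices. For $X\in\mathcal S_n$, let $t_+(X)$ and $t_-(X)$ be the traces of its positive and negative parts. The Pucci operators with ellipticity constants $1$ and $K$ are
$$\mathcal M^+_K(X)=Kt_+(X)-t_-(X),\qquad \mathcal M^-_K(X)=t_+(X)-Kt_-(X).$$
We write $B_r$ for the ball of radius $r$, and $Q_r$ for the open cube of side $r$, centered at the origin. For $u\in C(B_1)$, let $\underline\Theta(u)(x)$ be the least opening of a concave paraboloid that lies below $u$ in $B_1$ and touches it at $x$. The \emph{singular set} $\Sing(u)$ consists of the points near which $u$ is not $C^2$.

\begin{defn}
Let $\mathcal F(n,K)$ be the class of $F\in C^1(\mathcal S_n)$ such that $F(0)=0$, $I_n\le DF\le KI_n$, and $DF$ is uniformly continuous. Define
\begin{align*}
\delta(n,K)&=\inf\{n-\dim_{\mathcal H}\Sing(u)\},\\
p(n,K)&=\sup\{p>0:\ |D^2u|\in L^p_{\rm loc}\text{ for all }u\},
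\end{align*}
where $u$ ranges over all viscosity solutions of $F(D^2u)=0$, with $F\in\mathcal F(n,K)$, in domains of $\R^n$. Here $D^2u$ is the pointwise Hessian, which exists almost everywhere.
\end{defn}

The following is \cite[Theorem 1 and Remark 5.4]{ASS}.

\begin{prop}[\cite{ASS}]\label{ASSprop}
Suppose that $\e>0$ is such that every bounded viscosity solution of $\mathcal M_K^-(D^2u)\le0$ in $B_1$ satisfies
\begin{equation}\label{w2e}
\big|\{\underline\Theta(u)>t\sup_{B_1}|u|\}\cap B_{1/2}\big|\le C(n,K)\,t^{-\e}\quad\text{for all }t\ge1.
\end{equation}
Then $\delta(n,K)\ge\e$.
\end{prop}

Applying \eqref{w2e} to $u$ and $-u$ also gives $p(n,K)\ge\e$. It was conjectured in \cite{ASS} that \eqref{w2e} holds with $\e=2/(K+1)$ in every dimension. Le \cite{Le} obtained the first polynomial bound, $\e\ge c(n)K^{-n-1}$, and Mooney \cite{Mo} improved it to $\e\ge\frac14(2nK)^{1-n}$. Nascimento and Teixeira disproved the conjecture for $n\ge3$ in \cite{NT1} and proved it in the plane in \cite{NT2}.

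The examples in these works are supersolutions, so they give no upper bound for $\delta(n,K)$ or $p(n,K)$. They leave open whether the deterioration of $\e$ is a feature of solutions or only of the method of proof. Our main theorem shows that it is a feature of solutions.

\begin{thm}\label{main}
There are absolute constants $c_0>0$, $n_0$ and $K_0$ such that, for all $n\ge n_0$ and $K\ge K_0$,
$$K^{-2n}\le\delta(n,K)\le K^{-c_0n}\qquad\text{and}\qquad K^{-2n}\le p(n,K)\le K^{-c_0n}.$$
\end{thm}

In other words, $\log(1/\delta)$ and $\log(1/p)$ are both comparable to $n\log K$. The lower bounds follow from a small change in Mooney's argument. The new content is the pair of upper bounds, which come from a single example.

\begin{thm}\label{example}
For $n\ge n_0$ and $K\ge K_0$, there are $F\in\mathcal F(n,K)\cap C^\infty$, with bounded derivatives of every positive order, a relatively closed set $\Sigma\subset Q_1$, and a viscosity solution $u\in C^{1,1/2}(Q_1)$ of $F(D^2u)=0$ with the following properties.
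\begin{enumerate}
\item[(i)] $u$ is smooth outside $\Sigma$, and no $C^2$ function touches $u$ from above or below at a point of $\Sigma$.
\item[(ii)] $\dim_{\mathcal H}\Sigma\ge n-K^{-c_0n}$.
\item[(iii)] $|D^2u|\notin L^p_{\rm loc}(Q_1)$ for $p=K^{-c_0n}$.
\end{enumerate}
\end{thm}

Two consequences should be noted. First, $\delta$ and $p$ admit no lower bound $c(n)K^{-\gamma}$ with $\gamma$ independent of $n$. The growth with $n$ of the powers in \cite{Le,Mo} is therefore unavoidable, even for solutions of smooth autonomous equations. Second, for the fixed ratio $K=K_0$, both quantities tend to zero exponentially as $n\to\infty$.

Let us describe the construction. As in \cite{NV1,NV2,Chu}, we look for a function $u$ such that all the differences $D^2u(x)-D^2u(x')$ are uniformly indefinite, and we produce $F$ afterwards. Instead of using homogeneous singular solutions, we add oscillations of increasing frequency, in the spirit of Nash \cite{Na}. The coordinates are split into three blocks. On one block, the Hessian of the $j$th oscillation contains a traceless matrix that records the position of the point. The next oscillation raises the frequency only in the other two blocks, so it leaves this record readable, and it writes a larger record on another block. A record can be read unless a fixed fraction of the coordinates fall in certain short intervals. This has probability $K^{-cn}$, and where it happens we stop the iteration. The set where we never stop is $\Sigma$.

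We do not find the best value of $c_0$, and the constants $n_0$ and $K_0$ are large. In particular, we do not know whether the exponential decay in $n$ persists for $K$ close to $1$.

Section \ref{block_sec} constructs one oscillation. In Section \ref{iter_sec}, we superpose the oscillations and prove the key estimate, Proposition \ref{key}. Theorems \ref{main} and \ref{example} are proved in Section \ref{pf_sec}.

\section{The building block}\label{block_sec}

In Sections \ref{block_sec} and \ref{iter_sec}, $n=12m$ and $b$ are integers larger than suitable absolute constants. The constants $c,C>0$ are absolute; in particular, they do not depend on $n$ or $b$.

We write $|X|_1$, $|X|_2$, $|X|_\infty$ for the trace, Frobenius and operator norms, and $X_T$ for the principal submatrix with index set $T$. We use the standard facts
$$t_\pm(X)\ge t_\pm(X_T),\qquad |X|_1\ge|X_T|_1,\qquad |t_\pm(X)-t_\pm(X')|\le|X-X'|_1,$$
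and that $t_+$ is nondecreasing and $t_-$ is nonincreasing in $X$. When two points are under consideration, $[U]$ denotes the value of $U$ at the first point minus its value at the second.

Our first lemma encodes a real number by a bounded vector, with a weight on each of its digits. It is a variant of Assouad's embedding \cite{As}. Let $\langle t\rangle=\dist(t,\mathbb Z)$ and
$$\rho(t)=\max_{k\ge0}\,b^{-k/6}\langle b^{-k}t\rangle.$$
From the definition, for integers $k\ge0$,
\begin{equation}\label{rho}
\langle t\rangle\le\rho(t)\le\tfrac12,\qquad \rho(b^kt)\le b^k\rho(t),\qquad \rho(b^{-k}t)\le b^{k/6}\rho(t).
\end{equation}
Taking the least $k\geq 0$ with $|t|\le b^k/2$, we also find
\begin{equation}\label{rholow}
\rho(t)\ge c(b)\min\{|t|,|t|^{-1/6}\}.
\end{equation}

\begin{lem}[Encoding]\label{code}
There is a smooth map $E:\R\to\mathbb C^8=\R^{16}$, whose first complex component has modulus one, such that $|E^{(l)}|\le C_l$ for all $l\ge0$ and
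$$\rho(s-t)\le|E(s)-E(t)|,\qquad |E^{(l)}(s)-E^{(l)}(t)|\le C\rho(s-t)\quad(l=0,1,2).$$
\end{lem}

\begin{proof}
Let $\mu=b^{-1/6}$ and $\gamma_k(t)=\mu^ke^{2\pi it/b^k}$. Define $E=(E_0,\dots,E_7)$ by $E_0=\gamma_0$ and $E_r=\sum_{k\ge0}\gamma_{r+7k}$ for $1\le r\le7$.

Put $\delta_k=\langle b^{-k}(s-t)\rangle$, $\tau_k=\mu^k\delta_k$ and $\rho=\max_k\tau_k$. Then $4\tau_k\le|\gamma_k(s)-\gamma_k(t)|\le2\pi\tau_k$. Let $k_0\le\infty$ be the first index $k\ge1$ with $\delta_k>1/(2b)$. For $1\le k<k_0$ we have $\delta_{k-1}=b\delta_k$, so $\tau_k=(\mu/b)^k\tau_0$. For $k\ge k_0+7$,
$$\tau_k\le\tfrac12\mu^k\le b\mu^{k-k_0}\tau_{k_0}=\mu^{k-k_0-6}\tau_{k_0}.$$
Hence the $\tau_k$ with $k\notin\{0,k_0,\dots,k_0+6\}$ have sum at most $4\mu\rho$. This gives $\sum_k\tau_k\le9\rho$, and the upper bounds follow by termwise differentiation. The maximum $\rho$ is attained at one of the listed indices, and these indices occur in different components of $E$. Thus $|E(s)-E(t)|\ge(4-8\pi\mu)\rho\ge\rho$.
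\end{proof}

Next, we convert vectors into matrices that remain indefinite when a small proportion of the rows and columns is deleted. The proof is a standard Gaussian argument of Dvoretzky type.

\begin{lem}[Indefinite matrices]\label{mat}
There are absolute constants $C_1$ and $\beta\in(0,1/100]$, and a linear map $B:\R^{16n+1}\to\mathcal S_m$, such that each $B(\xi)$ has zero diagonal,
$$|B(\xi)|_\infty\le C_1n^{-1/2}|\xi|,\qquad\text{and}\qquad t_\pm(B(\xi)_T)\ge c\sqrt n\,|\xi|$$
whenever $T\subset\{1,\dots,m\}$ omits at most $2\beta n$ indices.
\end{lem}

\begin{proof}
Let $\Gamma$ be a $\binom m2\times(16n+1)$ matrix of independent standard Gaussians. Let $B(\xi)$ have zero diagonal and have $\frac2m\Gamma\xi$ as its list of entries above the diagonal. For unit vectors $\xi$ and $z$, the variable $z\cdot B(\xi)z$ is a centered Gaussian of variance at most $8/m^2$. A union bound over $\frac14$-nets of the two unit spheres, which have at most $9^{16n+1}$ and $9^m$ points, gives the bound on $|B(\xi)|_\infty$ for all $\xi$ with probability at least $3/4$. With probability at least $1-2e^{-2}$, the least singular value of $\Gamma$ is at least $\binom m2^{1/2}-\sqrt{16n+1}-2\ge m/2$; see \cite[Corollary 5.35]{Ve}. We can therefore fix $\Gamma$ so that, in addition, $|B(\xi)|_2\ge|\xi|$ for all $\xi$.

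Let $\beta=\min\{1/(8C_1^2),1/100\}$. Each row of $B(\xi)$ has length at most $|B(\xi)|_\infty$, so
$$|B(\xi)_T|_2^2\ge|\xi|^2-4\beta C_1^2|\xi|^2\ge\tfrac12|\xi|^2.$$
Since $B(\xi)_T$ is traceless, $2t_\pm(B(\xi)_T)=|B(\xi)_T|_1\ge|B(\xi)_T|_2^2/|B(\xi)|_\infty$, and the lemma follows.
\end{proof}

We now define the oscillation. For $i=1,2,3$, let
$$J_i=\Big\{t\in\R:\ \Big\langle t-\frac1{2b}\Big\rangle\le\frac i{8b}\Big\}\subset\Big(0,\frac1b\Big)+\mathbb Z.$$
Choose smooth $1$-periodic functions $g,f,\zeta$, with $k$th derivatives bounded by $C_kb^k$ for $k\geq0$, such that
\begin{itemize}
\item $g'=1$ outside $J_1$;
\item $f''=-1$ outside $J_2$, $f''\ge-1$ everywhere, and $f''\ge0$ on $J_1$;
\item $0\le\zeta\le1$, $\zeta=1$ on $J_2$, and $\zeta=0$ outside $J_3$.
\end{itemize}
Thus $g$ is a smoothed sawtooth. For $f$, take $f''=\eta/\int_0^1\eta-1$, where $\eta$ is a bump function equal to $1$ on $J_1$ and supported in $J_2$. Fix also a smooth $\psi:\R\to[0,1]$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$.

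Split $\{1,\dots,n\}$ into three \emph{blocks} $Z_0,Z_1,Z_2$, and each block into four \emph{groups} of $m$ indices. Give each group $G$ a sign $\sigma_G=\pm1$, with two groups of each sign in every block. For $y\in\R^n$ and $v\ge0$, let
$$g_G=(g(y_a))_{a\in G}\in\R^m,\qquad \xi_G=\big((\mathbf 1_{a\notin G}\,E(y_a/b^2))_{a=1}^n,\ \sqrt n\,v\big)\in\R^{16n+1},$$
and define
$$P_G(y,v)=\tfrac12\,g_G\cdot B(\xi_G)g_G+\sigma_Gb^3\sum_{a\in G}f(y_a),\qquad \Pi(y,v)=\psi(v)\sum_GP_G(y,v).$$
The variable $v$ will switch the iteration off. We measure the distance between $(y,v)$ and $(y',v')$ by
$$\Delta=d(y,y')+\min\{1,|v-v'|\}\le\tfrac32,\qquad d(y,y')^2=\frac1n\sum_{a=1}^n\rho\Big(\frac{y_a-y_a'}{b^2}\Big)^2.$$
By \eqref{rho},
\begin{equation}\label{per}
\langle y_a-y_a'\rangle\le b^2\rho\big((y_a-y_a')/b^2\big).
\end{equation}

\begin{lem}[Upper bounds]\label{upper}
Let $U$ be any of $\Pi_v$, $\Pi_{vv}$, $D_y\Pi_v$, $D_y^2\Pi$, where vectors carry the Euclidean norm and matrices the trace norm. Then $|U|\le Cb^5n$ and $|[U]|\le Cb^8n\Delta$.
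\end{lem}

\begin{proof}
Since $\Pi=0$ for $v\ge2$, we may assume that $v,v'\in[0,2]$. By Lemma \ref{code} and \eqref{per},
\begin{equation}\label{vec}
|g_G|+|\xi_G|\le C\sqrt n,\qquad |[g_G]|+|[\xi_G]|\le Cb^3\sqrt n\,\Delta.
\end{equation}
Similarly, for $k=1,2$, consider the list of $k$th derivatives of the entries of $g_G$ or of $\xi_G$, each with respect to its own variable $y_a$. Its entries are bounded by $Cb^k$, and its increment has length at most $Cb^{k+3}\sqrt n\,\Delta$.

The trilinear form $\mathcal T(z,z',\xi)=z\cdot B(\xi)z'$ has norm at most $C_1n^{-1/2}$. Hence $\mathcal T(g_G,g_G,\xi_G)$ is bounded by $Cn$, and its increment by $Cb^3n\Delta$. Its first and second derivatives in $y$ consist of terms of two kinds.

If all the derivatives fall on one argument, we get a vector or a diagonal matrix. Its entries are the products of the entries of one of the above lists with the corresponding entries of $\mathcal T(\cdot,g_G,\xi_G)$ or $\mathcal T(g_G,g_G,\cdot)$. These two vectors obey the bounds \eqref{vec}. By the Cauchy--Schwarz inequality, such a term has $\ell^1$ norm at most $Cb^2n$, and its increment has $\ell^1$ norm at most $Cb^5n\Delta$.

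If two derivatives fall on different arguments, we get a matrix $Y_1^TYY_2$. Here $Y$ represents $\mathcal T(\cdot,\cdot,\xi_G)$ or $\mathcal T(g_G,\cdot,\cdot)$, and $Y_1,Y_2\in\{D_yg_G,D_y\xi_G\}$. We have
$$|Y|_\infty\le C,\quad |[Y]|_\infty\le Cb^3\Delta,\quad |Y_i|_\infty\le Cb,\quad |[Y_i]|_2\le Cb^4\sqrt n\,\Delta.$$
Since $|X|_1\le\sqrt n|X|_2\le n|X|_\infty$ for $n\times n$ matrices, the same bounds $Cb^2n$ and $Cb^5n\Delta$ hold in the trace norm.

A derivative in $v$ replaces $\xi_G$ by $(0,\dots,0,\sqrt n)$, which is covered by the same argument. The terms containing $f$ contribute at most $Cb^5n$ and $Cb^8n\Delta$. Multiplication by $\psi$, $\psi'$ or $\psi''$ preserves these bounds.
\end{proof}

In the next lemma, nothing is assumed about the second point.

\begin{lem}[Indefiniteness on a block]\label{lower}
Let $Z$ be a block. Suppose that $0\le v\le1$ and that $y_a\in J_2$ for at most $\beta n$ indices $a\in Z$. Then, for all $y'\in\R^n$ and $v'\ge0$,
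$$t_\pm\big([D_y^2\Pi]_Z\big)\ge cn\Delta.$$
\end{lem}

\begin{proof}
{\it Step 1: Reduction to one group.} Let $G\subset Z$ be a group and let $G'\ne G$. The function $P_{G'}$ depends on the variables $y_a$, $a\in G$, only through $E(y_a/b^2)$, and it is affine in these vectors. So $(D_y^2P_{G'})_G$ is diagonal. Its entries are the products of $b^{-4}E''(y_a/b^2)$ with the corresponding entries of $\frac12\mathcal T(g_{G'},g_{G'},\cdot)$. By \eqref{vec} and the Cauchy--Schwarz inequality,
$$\big|[D_y^2\Pi]_G-Y_G\big|_1\le Cb^{-1}n\Delta,\qquad\text{where } Y_G=[\psi(v)D_y^2P_G]_G.$$
It is therefore enough to find, for each sign, a group $G\subset Z$ with $t_\pm(Y_G)\ge cn\Delta$.

We treat $t_-$, using the two groups $G_1,G_2\subset Z$ with $\sigma_G=1$. The proof for $t_+$ is the same with the other two groups, after replacing $P_G$ by $-P_G$ and $B$ by $-B$. Since $\xi_G$ does not depend on $y_a$ for $a\in G$, we have, for $a\ne a'$ in $G\in\{G_1,G_2\}$,
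\begin{equation}\label{entries}
\partial_a\partial_{a'}P_G=g'(y_a)g'(y_{a'})B(\xi_G)_{aa'},\qquad \partial_a^2P_G=g''(y_a)\,(B(\xi_G)g_G)_a+b^3f''(y_a).
\end{equation}
Note that $\psi(v)=1$. Let $\chi=\psi(v')$ and $\xi_G'=\xi_G(y',v')$. If $\chi>0$, then $v'<2$ and $|\xi_G'|\le C\sqrt n$. Set
$$T_G=\{a\in G:\ y_a\notin J_2,\ y_a'\notin J_1\},\qquad T_G'=\{a\in G:\ y_a\notin J_2,\ y_a'\in J_1\}.$$

{\it Step 2: The case when $T_G'$ has at least $\beta n$ elements for some $G\in\{G_1,G_2\}$.} For $a\in T_G'$, we have $g''(y_a)=0$, $f''(y_a)=-1$ and $f''(y_a')\ge0$. By \eqref{entries} and the Cauchy--Schwarz inequality,
$$\tr\,(Y_G)_{T_G'}\le-b^3\beta n+Cb^2n\le-n.$$
Hence $t_-(Y_G)\ge n\ge\frac23n\Delta$.

{\it Step 3: The remaining case.} Now, for both groups, $T=T_G$ omits at most $2\beta n$ indices of $G$. By \eqref{entries}, the restriction of $\psi D_y^2P_G$ to $T$ equals $B(\xi_G)_T-b^3I$ at $(y,v)$. At $(y',v')$, it is at least $\chi B(\xi_G')_T-b^3I$. Thus $(Y_G)_T\le B(\xi_G-\chi\xi_G')_T$, and Lemma \ref{mat} gives
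$$t_-(Y_G)\ge c\sqrt n\,|\xi_G-\chi\xi_G'|.$$
Since the first component of $E$ has modulus one, $|\xi_G-\chi\xi_G'|\ge(1-\chi)\sqrt{n-m}$. This finishes the proof if $\chi=0$. If $\chi>0$, it gives
$$|\xi_G-\xi_G'|\le|\xi_G-\chi\xi_G'|+C(1-\chi)\sqrt n\le C|\xi_G-\chi\xi_G'|.$$
Every index lies outside $G_1$ or outside $G_2$. By Lemma \ref{code},
$$|\xi_{G_1}-\xi_{G_1}'|^2+|\xi_{G_2}-\xi_{G_2}'|^2\ge n\,d(y,y')^2+n|v-v'|^2\ge\tfrac12n\Delta^2.$$
So one of the two groups has the required property.
\end{proof}

\section{Iteration and separation of Hessians}\label{iter_sec}

Let $N=b^{180}$, and read the index of $Z_j$ modulo $3$. Define diagonal matrices $L_j$ by $L_0=I_n$ and
$$L_{j+1}=L_j\ \text{ on }Z_j,\qquad L_{j+1}=NL_j\ \text{ on the other two blocks}.$$
The largest entry of $L_j$ is $\nu_j=N^{\lceil2j/3\rceil}$, and this is its value on $Z_j$. All its entries are at least $\nu_j/N$. For $0\le k\le j$,
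\begin{equation}\label{scales}
L_{j-k}=N^{-\lceil2k/3\rceil}L_j\ \text{ on }Z_j,\qquad L_{j-k}=N^{-\lfloor2k/3\rfloor}L_j\ \text{ on }Z_{j-k}.
\end{equation}
Set
$$A_j=(b^{14}N)^{-j},\qquad M_j=A_j\nu_j^2,\qquad\text{so that}\quad b^{46j}\le M_j\le N^2b^{46j}.$$
The stopping rule is given by the nonnegative functions
$$W_j(y)=3-3\psi\Big(\frac2{\beta n}\sum_{a\in Z_j}\zeta(y_a)\Big),\qquad V_0=0,\qquad V_{j+1}(x)=3V_j(x)+W_j(L_jx).$$
Finally, let
$$w_j(x)=A_j\,\Pi(L_jx,V_j(x)),\qquad u_k=\sum_{j=0}^kw_j,\qquad u=\sum_{j=0}^\infty w_j.$$
We write $w_j(x)=A_j\Phi_j(L_jx)$, where $\Phi_j(y)=\Pi(y,v_j(y))$ and $v_j(y)=V_j(L_j^{-1}y)$. Since $W_i$ depends only on the coordinates in $Z_i$, \eqref{scales} gives
\begin{equation}\label{vj}
v_j(y)=\sum_{k=1}^j3^{k-1}W_{j-k}(\lambda_ky),\qquad\lambda_k=N^{-\lfloor2k/3\rfloor}.
\end{equation}
Given $x,x'\in\R^n$, let $\Delta_j$ be the distance $\Delta$ between $(L_jx,V_j(x))$ and $(L_jx',V_j(x'))$.

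\begin{lem}\label{onegen}
For all $x,x'\in\R^n$ and $j\ge0$, the following hold.
\begin{enumerate}
\item[(i)] $\Delta_{j+1}\le2N\Delta_j$ and $\Delta_j\le2N^{1/6}\Delta_{j+1}$.
\item[(ii)] With increments taken between $y=L_jx$ and $y'=L_jx'$, and with $D_y^2\Pi$ evaluated at $v=v_j$,
$$\big|[D^2\Phi_j]\big|_1\le b^{13}n\Delta_j,\qquad \big|[D^2\Phi_j-D_y^2\Pi]_{Z_j}\big|_1\le b^{-1}n\Delta_j.$$
\end{enumerate}
\end{lem}

\begin{proof}
For $y,y'\in\R^n$, let $e_i(y,y')^2=\frac1n\sum_{a\in Z_i}\langle y_a-y_a'\rangle^2$. Direct differentiation gives
\begin{equation}\label{W}
|DW_i|+|D^2W_i|_1\le Cb^2,\qquad |[W_i]|\le Cb\,e_i,\qquad |[DW_i]|+|[D^2W_i]|_1\le Cb^3e_i.
\end{equation}

(i) Let $d_j=d(L_jx,L_jx')$. By \eqref{rho}, $d_{j+1}\le Nd_j$ and $d_j\le N^{1/6}d_{j+1}$. Since $L_{j+1}=L_j$ on $Z_j$, \eqref{per} and \eqref{W} show that
$$\big|[V_{j+1}]-3[V_j]\big|\le Cb^3\min\{d_j,d_{j+1}\}.$$
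Both inequalities follow, because $N^{1/6}=b^{30}$.

(ii) By \eqref{rho} and \eqref{per}, $e_i(\lambda_ky,\lambda_ky')\le b^2\lambda_k^{-1/6}d(y,y')$. Each differentiation of the $k$th term of \eqref{vj} produces a factor $\lambda_k$, and $\sum_k3^k\lambda_k^{5/6}\le C$. Hence
$$|Dv_j|+|D^2v_j|_1\le Cb^2,\qquad |[Dv_j]|+|[D^2v_j]|_1\le Cb^5\Delta_j.$$
Only the terms with $3\mid k$ depend on the coordinates in $Z_j$, and $\sum_{3\mid k}3^k\lambda_k^{5/6}\le N^{-1}$. For derivatives in the directions of $Z_j$, both bounds therefore improve by a factor $N^{-1}$. Now
$$D^2\Phi_j-D_y^2\Pi=D_y\Pi_v\otimes Dv_j+Dv_j\otimes D_y\Pi_v+\Pi_{vv}\,Dv_j\otimes Dv_j+\Pi_v\,D^2v_j.$$
By Lemma \ref{upper}, the increment of the right-hand side has trace norm at most $Cb^{12}n\Delta_j$. Its restriction to $Z_j$ has trace norm at most $Cb^{12}N^{-1}n\Delta_j$. Together with the bound on $[D_y^2\Pi]$ in Lemma \ref{upper}, this proves (ii).
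\end{proof}

\begin{prop}[Separation of Hessians]\label{key}
Suppose that $V_{j+1}(x)\le2$. Let $x'\in\R^n$ be arbitrary, let $k\in\{j,j+1\}$, and put $X=D^2u_k(x)-D^2u_k(x')$. Then
$$t_\pm(X)\ge cnM_j\Delta_j\qquad\text{and}\qquad |X|_1\le N^2\,t_\pm(X).$$
\end{prop}

\begin{proof}
We have $V_j(x)\le2/3$ and $W_j(L_jx)<3$. The second inequality implies that $(L_jx)_a\in J_2$ for fewer than $\beta n$ indices $a\in Z_j$. Thus Lemma \ref{lower} applies with $Z=Z_j$. Together with Lemma \ref{onegen}(ii), it gives
$$t_\pm\big([D^2w_j]_{Z_j}\big)\ge cnM_j\Delta_j.$$

On $Z_j$, the other terms are small. Since $L_{j+1}=\nu_jI$ on $Z_j$, Lemma \ref{onegen} gives
$$\big|[D^2w_{j+1}]_{Z_j}\big|_1\le A_{j+1}\nu_j^2\cdot b^{13}n\cdot2N\Delta_j=2b^{-1}nM_j\Delta_j.$$
For $1\le i\le j$, Lemma \ref{onegen} and \eqref{scales} give
$$\big|[D^2w_{j-i}]_{Z_j}\big|_1\le M_j\,(b^{14}N)^iN^{-4i/3}\cdot b^{13}n\cdot(2N^{1/6})^i\Delta_j=b^{13}(2b^{-16})^i\,nM_j\Delta_j.$$
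These errors have sum at most $Cb^{-1}nM_j\Delta_j$. The first assertion follows, since $t_\pm(X)\ge t_\pm(X_{Z_j})$.

For the second, Lemma \ref{onegen}(ii) gives $|X|_1\le b^{13}n\sum_{i\le j+1}M_i\Delta_i$. By Lemma \ref{onegen}(i) and the bound $\nu_{j-i}\le N^{2(1-i)/3}\nu_j$,
$$M_{j+1}\Delta_{j+1}\le2b^{-14}N^2M_j\Delta_j,\qquad M_{j-i}\Delta_{j-i}\le N^{4/3}(2b^{-16})^iM_j\Delta_j\quad(0\le i\le j).$$
Hence $|X|_1\le Cb^{-1}N^2nM_j\Delta_j\le N^2t_\pm(X)$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{example}}\label{pf_sec}

We first state the extension lemma that produces the operator. The idea goes back to \cite{NV1}. We include a proof because our set of Hessians is unbounded and we need uniform bounds on the derivatives of $F$. In the lemma and its proof, balls are taken in $\mathcal S_n$.

\begin{lem}[Extension]\label{ext}
Let $S\subset\mathcal S_n$ be nonempty, with $\mathcal M^-_\Lambda(A-A')\le0$ for all $A,A'\in S$. Suppose that there are $r>0$ and smooth functions $F_A$ on $B_r(A)$, for $A\in S$, such that $F_A=0$ on $S\cap B_r(A)$ and $I_n\le DF_A(A)\le\Lambda I_n$. Suppose also that their derivatives of each order are bounded independently of $A$. Then there is $F\in C^\infty(\mathcal S_n)$, with bounded derivatives of every positive order, such that $F=0$ on $S$ and $\frac12I_n\le DF\le2\Lambda I_n$.
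\end{lem}

\begin{proof}
After decreasing $r$, we have $\frac34I_n\le DF_A\le\frac32\Lambda I_n$ on $B_r(A)$. Let $s=\dist(\cdot,S)$, and let $\{A_i\}$ be a maximal $r/8$-separated subset of $S$. Take a partition of unity $\{\varphi_i\}$ on $\{s<r/8\}$, subordinate to the balls $B_{r/2}(A_i)$, with uniformly bounded derivatives. Put $F_1=\sum_i\varphi_iF_{A_i}$. On $\{s<r/8\}\cap B_{r/2}(A_i)$ we have $|F_{A_i}|\le Cs$. Therefore $|F_1|\le Cs$ and $DF_1=\sum_i\varphi_iDF_{A_i}+O(s)$. So $\frac23I_n\le DF_1\le\frac53\Lambda I_n$ on $\{s<r'\}$ for some $r'>0$.

The function $F_0(X)=\inf_{A\in S}\mathcal M^+_\Lambda(X-A)$ vanishes on $S$, is Lipschitz, and satisfies $I_n\le DF_0\le\Lambda I_n$ almost everywhere. Let $F_\tau$ and $s_\tau$ be the mollifications of $F_0$ and $s$ at scale $\tau$. Then $I_n\le DF_\tau\le\Lambda I_n$, $|F_\tau|\le C(s+\tau)$, $|s_\tau-s|\le\tau$ and $|Ds_\tau|\le1$. Given $\ell\ge1$, choose $\tau$ with $\tau e^{2\ell}<r'$, and set
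$$\chi=\psi\Big(\frac1\ell\log\Big(1+\frac{s_\tau}\tau\Big)\Big),\qquad F=\chi F_1+(1-\chi)F_\tau.$$
Then $\chi=1$ on $S$, $\chi$ is supported in $\{s<r'\}$, and $|D\chi|\le C/(\ell(s+\tau))$. Hence $DF=\chi DF_1+(1-\chi)DF_\tau+O(1/\ell)$. It suffices to take $\ell$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
In Steps 1--4, $n=12m$ and $b$ are fixed as in Sections \ref{block_sec} and \ref{iter_sec}, and constants may depend on them, but not on $j$. By \eqref{vj}, the derivatives of $\Phi_j$ of each order are bounded uniformly in $j$. Thus
\begin{equation}\label{Dk}
|D^kw_j|\le C_kA_j\nu_j^k.
\end{equation}
Since $A_j\nu_j^{3/2}\le Cb^{-14j}$, the series for $u$ converges in $C^{1,1/2}(\R^n)$.

\smallskip
{\it Step 1: The singular set.} Let $\Omega=(1/b,1)^n$. On $\Omega$ we have $V_1=0$. Define
$$\Sigma=\{x\in\Omega:\ V_j(x)=0\text{ for all }j\},\qquad j(x)=\sup\{j\ge0:\ V_{j+1}(x)\le2\}.$$
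The set $\Sigma$ is relatively closed. Since $V_{j+1}\ge3V_j\ge0$, we have $j(x)=\infty$ exactly when $x\in\Sigma$. If $x\in\Omega\setminus\Sigma$, then $u=u_k$ near $x$ for every $k\ge j(x)+1$. So $u$ is smooth in $\Omega\setminus\Sigma$, and we write $H=D^2u$ there.

Fix $x^*\in\Omega$ with $Nx^*_a\in J_2$ for all $a$. Then $V_2(x^*)=3$, so $D^2u_k(x^*)$ is bounded in $k$. If $j\ge2$ and $V_{j+1}(x)\le2$, then $\Delta_j\ge1$ for the pair $x,x^*$. Proposition \ref{key} therefore gives
\begin{equation}\label{large}
t_\pm(D^2u_k(x))\ge c\,b^{46\min\{k,j(x)\}}-C\qquad(x\in\Omega,\ k\ge0).
\end{equation}

Suppose that a $C^2$ function $\varphi$ touches $u$ from above at $x_0\in\Sigma$. We may assume that the contact is strict. Then $u_k-\varphi$ has a local maximum at points $x_k\to x_0$, so $t_+(D^2u_k(x_k))$ is bounded. On the other hand, $j(x_k)\to\infty$, because every $V_j$ is continuous and vanishes at $x_0$. This contradicts \eqref{large}. Touching from below is excluded in the same way.

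\smallskip
{\it Step 2: The set of Hessians.} For $x,x'\in\Omega\setminus\Sigma$, apply Proposition \ref{key} with $j=\max\{j(x),j(x')\}$ and $k=j+1$, exchanging the two points if necessary. With $\Lambda=N^2$, we obtain
\begin{equation}\label{achronal}
\mathcal M^-_\Lambda\big(H(x)-H(x')\big)\le0.
\end{equation}
Using \eqref{rholow}, we also obtain
$$|H(x)-H(x')|\ge cM_j\min\{\nu_j|x-x'|,\ \nu_j^{-1/6}\}.$$
Now $M_j\nu_j^{-1/6}\ge c\,b^{26j}\ge c$, and $\kappa_j:=M_j\nu_j$ is comparable to $b^{166j}$. Hence there is $r_0>0$ such that
\begin{equation}\label{inj}
|H(x)-H(x')|\le r_0\quad\text{implies}\quad\kappa_{j(x)}|x-x'|\le C|H(x)-H(x')|.
\end{equation}

\smallskip
{\it Step 3: The equation.} Let $\Omega'=(\frac3{2b},\frac7{2b})^n\Subset\Omega$ and $S=H(\Omega'\setminus\Sigma)$. We check the remaining hypothesis of Lemma \ref{ext}. Let $A=H(x)\in S$ and $j=j(x)$. Then $V_{j+3}(x)>6$, while $|DV_{j+3}|\le C\nu_j\le C\kappa_j$. So, for $z$ in a ball about $0$ whose radius does not depend on $x$, the map
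$$h(z)=H(x+z/\kappa_j)=D^2u_{j+2}(x+z/\kappa_j)$$
is well defined. By \eqref{Dk}, $|D^kh|\le C_kM_j^{1-k}\le C_k$ for $k\ge1$. By \eqref{inj}, $|Dh(0)z|\ge c|z|$, and every $A'\in S$ sufficiently close to $A$ equals $h(z)$ for some $z$ with $|z|\le C|A'-A|$.

By \eqref{achronal}, $\mathcal M^-_\Lambda\le0$ on the subspace $Y=Dh(0)\R^n$. It follows that some matrix $a$ with $I_n\le a\le\Lambda I_n$ is orthogonal to $Y$. Otherwise, separating this compact convex set of matrices from $Y^\perp$ would give $X\in Y$ with $\mathcal M^-_\Lambda(X)>0$.

Let $\pi$ be the left inverse of $Dh(0)$ that vanishes on $Y^\perp$. The map $z\mapsto\pi(h(z)-A)$ has derivative $I_n$ at $0$. It has a local inverse $\theta$ on a ball of uniform size, with uniformly bounded derivatives of each order. Then
$$F_A(X)=\tr\Big(a\,\big(X-h(\theta(\pi(X-A)))\big)\Big)$$
vanishes on $S$ in a ball of uniform size about $A$, has uniformly bounded derivatives there, and satisfies $DF_A(A)=a$.

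Lemma \ref{ext} now gives, after multiplication by $2$, a smooth $F$ with $I_n\le DF\le4N^2I_n$ and $F(D^2u)=0$ in $\Omega'\setminus\Sigma$. By Step 1, there are no test functions at points of $\Sigma$. So $u$ is a viscosity solution in $\Omega'$, and $\Sing(u)=\Sigma\cap\Omega'$. Replacing $u$ by $u-\frac12x\cdot Ax$ and $F$ by $F(\cdot+A)$ for one fixed $A\in S$, we can arrange that $F(0)=0$; this does not affect (i)--(iii).

\smallskip
{\it Step 4: The size of $\Sigma$ and of the Hessian.} Equip $Q=[2/b,3/b)^n\Subset\Omega'$ with normalized Lebesgue measure. For $j\ge1$, let $\mathcal E_j\subset Q$ be the event that $\nu_jx_a\in[0,1/b)+\mathbb Z$ for at most $\beta n/2$ indices $a\in Z_j$. On $\mathcal E_j$ we have $W_j(L_jx)=0$. The event $\mathcal E_j$ depends on one base $b$ digit of each $x_a$, $a\in Z_j$, and different $j$ use different digits. So these events are independent. The complement of each has probability at most
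$$2^{n/3}b^{-\beta n/2}\le\vartheta:=b^{-\beta n/4}\le\tfrac12,$$
provided that $b$ exceeds an absolute constant.

Let $\mathbb P_i$ be normalized Lebesgue measure on $\mathcal E_1\cap\dots\cap\mathcal E_i$, a set on which $V_{i+1}=0$. The events $\mathcal E_l$ with $l\ge j+2$ are independent of the $b$-adic cubes of side $1/(b\nu_j)$. Hence, for every $i$, such a cube has $\mathbb P_i$-measure at most
$$C(1-\vartheta)^{-j}\nu_j^{-n}\le Ce^{2\vartheta j}\nu_j^{-n}\le C\nu_j^{-(n-\vartheta)}.$$
A weak limit $\mathbb P$ of the $\mathbb P_i$ is a probability measure on $\Sigma\cap\overline Q$ with $\mathbb P(B_r(x))\le Cr^{n-\vartheta}$ for all $x$ and $r$. By the mass distribution principle,
$$\dim_{\mathcal H}(\Sigma\cap\overline Q)\ge n-\vartheta.$$

By the partial regularity theorem of \cite{ASS}, $\Sigma\cap\Omega'$ is a null set. At the other points of $\mathcal E_1\cap\dots\cap\mathcal E_j$, we have $j\le j(x)<\infty$, so \eqref{large} gives $|D^2u|\ge c\,b^{46j}$ for large $j$. Thus, for every $p\ge\vartheta$,
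$$\int_Q|D^2u|^p\,dx\ge c\,e^{-2\vartheta j}\,b^{46pj}\to\infty\quad\text{as }j\to\infty.$$

\smallskip
{\it Step 5: Choice of the parameters.} Given $n\ge n_0$ and $K\ge K_0$, let $n'=12\lfloor n/12\rfloor\ge n/2$, and let $b$ be the largest integer with $4b^{360}\le K$. If the absolute constants $n_0$ and $K_0$ are large enough, the construction applies in $\R^{n'}$ and $K\le b^{361}$. Then $4N^2\le K$ and
$$\vartheta=b^{-\beta n'/4}\le K^{-c_0n},\qquad c_0=\beta/3000.$$
Rescale $\Omega'$ to the unit cube in a way that preserves Hessians. Extend $u$ as a function independent of the last $n-n'$ variables, and add $\sum_{a>n'}X_{aa}$ to $F$. This preserves the codimension of $\Sigma$, the absence of test functions on $\Sigma$, and the divergence of the integral. The theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bounds follow from Theorem \ref{example}. For the lower bounds, we use the proof of \cite[Theorem 2.1]{Mo}. It establishes \eqref{w2e} with $\e=1/(2J)$, where $J$ is the upper bound for the Jacobian of the contact map in \cite[Lemma 3.3]{Mo}. That Jacobian is $\det(2I_n+2X)$, where $X$ is a positive multiple of the Hessian at the contact point and satisfies $X\ge-I_n$ and $\mathcal M_K^-(X)\le0$. The value used in \cite{Mo} is $J=2(2nK)^{n-1}$. However,
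$$\tr X\le(K-1)\,t_-(X)\le(K-1)n,$$
so the arithmetic-geometric mean inequality allows $J=(2K)^n$. Thus \eqref{w2e} holds with $\e=\frac12(2K)^{-n}$, which is at least $K^{-2n}$ for $K\ge4$. Proposition \ref{ASSprop} and the sentence following it complete the proof.
\end{proof}

\end{document}
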